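# Invariant Measures for the Continuum Heisenberg Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Heisenberg model $\partial_tS=S\times\partial_x^2S$, also called the one dimensional Schrödinger map equation, has a global flow on Brownian paths in the sphere, and that this flow preserves the Gibbs measure. This holds on the line and on the circle, at every temperature. The flow is unique among weak solutions whose laws have bounded density. On the line it is the continuum limit of both the classical and the integrable spin chain. Through the Hasimoto transform it gives a flow for the focusing cubic Schrödinger equation which preserves white noise, modulo constant phases. As in Pickrell's approach to invariant measures for unitary loop groups, only polynomial loops are required to act directly.

## §0. General Introduction

Killip, Murphy and Visan [KMV1] discuss two well-known open problems: invariance of the Gibbs measure for the continuum Heisenberg model, and invariance of white noise for the focusing cubic Schrödinger equation. They solve lattice analogues of both. We solve the first problem, and obtain a version of the second in which the overall phase is factored out.

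### §0.1. Statement of results.

A prime denotes $\partial/\partial x$. The Heisenberg model, for a map $S$ into the unit sphere $S^2\subset\mathbb R^3$, is
$$\partial_tS=S\times S''=(S\times S')'.\tag{0.1.1}$$
Its Gibbs measure is formally $\exp(-\frac\beta2\int|S'|^2)\prod dS(x)$. Rescaling $x$ and $t$, we take $\beta=1$. The Gibbs measure is then the law $\nu$, on $\mathcal X=C(\mathbb R,S^2)$, of stationary Brownian motion with generator $\frac12\Delta$.

A typical path is not locally in $H^{1/2}$, the critical Sobolev space for (0.1.1). The current nevertheless exists for $\nu$-a.e. path, as a distribution given by an Itô integral:
$$J=J[S]=A',\qquad A(x)=\int_0^xS\times dS.\tag{0.1.2}$$

**(0.1.3) Definition.** An *admissible solution* on an interval $I\ni0$ is a jointly measurable $\mathcal X$-valued process $(S_t)_{t\in I}$, on any probability space, such that

(i) for some constant $\kappa$, the law of every $S_t$ is at most $\kappa\nu$;

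(ii) for $f\in C_c^\infty(\mathbb R)$ and $s,t\in I$, almost surely
$$\langle S_t-S_s,f\rangle=-\int_s^t\langle J[S_\tau],f'\rangle\,d\tau.$$

Condition (i) is the one used for regular Lagrangian flows (see [Am]). We do not assume that $S_t$ is a function of $S_0$.

**(0.1.4) Theorem.** *(a) There is a one parameter group $\Phi_t$ of measure-preserving automorphisms of $(\mathcal X,\nu)$, commuting with $SO(3)$, such that $S_t=\Phi_tS$ is an admissible solution on $\mathbb R$. It has a version which is locally Hölder continuous of every order less than $1/2$ in $x$ and $1/4$ in $t$.*

*(b) Every admissible solution satisfies $S_t=\Phi_tS_0$ almost surely, for each $t$.*

Now consider a chain of unit vectors with spacing $h$:
$$\dot X_j=h^{-2}(K_j-K_{j-1}),\qquad K_j=\dot\phi(X_j\cdot X_{j+1})\,X_j\times X_{j+1}.\tag{0.1.5}$$
Here $\dot\phi$ is the derivative of $\phi(r)=r$ (the classical chain), or of $\phi(r)=2\log(1+r)$ (the integrable chain). The Gibbs measure $\nu^{(h)}$ is the stationary Markov chain with transition density proportional to $\exp(\phi(X_j\cdot X_{j+1})/h)$.

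**(0.1.6) Theorem.** *For each small $h$, take a random solution of (0.1.5) which has law $\nu^{(h)}$ at every time. Place $X_j$ at $x=jh$ and interpolate by geodesics. As $h\to0$, the resulting field converges in law in $C(\mathbb R^2,S^2)$ to $(\Phi_tS)(x)$, where $S$ has law $\nu$.*

Let $k=(e_1,e_2,S)\in SO(3)$ be a frame which is parallel in $x$. The Hasimoto transform of $S$ is $u=S'\cdot(e_1+ie_2)$. For smooth solutions of (0.1.1), it satisfies
$$i\partial_tu+u''+\tfrac12|u|^2u=\theta(t)u,\tag{0.1.7}$$
where the real function $\theta$ depends on the choice of frame at $x=0$ ([Ha]).

Under $\nu$, the primitive of $u$ is the antidevelopment of $S$. It is a planar Brownian motion, independent of $k(0)$, and together with $k(0)$ it determines $S$ (see Chapter V of [IW]). Thus $(\mathcal X,\nu)/SO(3)$ is identified with complex white noise modulo constant phases, and (0.1.4) implies the following

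**(0.1.8) Corollary.** *The flow $\Phi_t$ descends to a measure-preserving flow $\Psi_t$ on white noise modulo constant phases.*

In (5.2.2) we show that $\Psi_t$ is the continuum limit of the focusing Ablowitz–Ladik lattice.

There are two measures on $\mathcal X$ attached to a circle of length $L$. The Gibbs measure $\nu_L^{\rm loop}$ is the law of a Brownian loop with uniform base point, repeated periodically. The measure $\nu_L^{\rm per}$ is the law of the path whose Hasimoto transform is $L$-periodic white noise, with $k(0)$ independent and Haar distributed.

**(0.1.9) Theorem.** *For every $L>0$, Theorem (0.1.4) holds with $\nu_L^{\rm loop}$ or $\nu_L^{\rm per}$ in place of $\nu$. In particular (0.1.8) holds for periodic white noise.*

**(0.1.10) Remarks.** (1) To my knowledge, no flow for (0.1.1) has previously been constructed at the regularity of the Gibbs measure. Weak solutions in $H^{1/2}$ are studied in [JS], and more regular stationary solutions in [GH]. The cubic Schrödinger equation is well-posed in $H^s(\mathbb R)$ for $s>-1/2$ ([HKV]), which excludes white noise. On the circle, white noise is a weak limit of invariant measures ([OQV]), but this does not produce a flow. The analogous problems are solved for KdV in [KMV2], and for wave maps into Lie groups in [Br].

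(2) The statements about white noise are limited in scope. Equation (0.1.7) is interpreted through (0.1.1), and on the line also through the lattice limit. We do not define $|u|^2u$, select a phase, or prove convergence of smooth solutions with mollified data. The defocusing equation is not treated.

### §0.2. Basic intuition.

Pickrell [Pi] seeks a Haar measure for the unitary form of a Kac–Moody group. His measure lives on a rough completion, on which only a small algebraic group is required to act. That group is generated by copies of $SU(2)$, and questions about the measure are reduced to the spheres $SU(2)/T$. Larger groups enter afterwards, as strong operator closures (see §3 of Part I and (3.8.4) of Part II there).

We take from this the idea of letting only polynomial loops act, with the spectral parameter $z$ of (0.1.1) as the loop variable. Time evolution corresponds formally to an exponential of $tz^2$, and we cannot apply this directly to a Brownian path. We can, however, apply the polynomial unitary loops
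$$\zeta P+(1-P),\qquad \zeta=\frac{1-z/\lambda}{1-z/\bar\lambda},$$
where $P$ is a rank one projection, that is, a point of $SU(2)/T$. A calculation on this sphere shows that the resulting transformations preserve $\nu$ exactly. They commute, so errors add under composition and are not amplified. The flow is then found in the strong operator closure of the group they generate.

No theorem of [Pi] is used, and several other ingredients are borrowed. The Lax pair is Takhtajan's [T]. The transformations are the classical Bäcklund transformations, and their commutativity is Bianchi's theorem (see [TU]). A pair of them is used as a discrete time step in [PSW]. Proving invariance by reversing a diffusion is the method of the Brownian Burke theorems of [OY]; see [CS] for discrete integrable systems. Approximation by commuting flows is due to Killip and Visan [KV], and was applied to random data in [KMV2].

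### §0.3. Table of Contents.

Part I. The Action of Polynomial Loops.

- §1. Estimates for Wiener Measure.
- §2. Rank One Transformations.

Part II. The Flow.

- §3. Existence.
- §4. Uniqueness.

Part III. Lattices and Loops.

- §5. Limits of Spin Chains.
- §6. The Circle.

# Part I. The Action of Polynomial Loops

## §1. Estimates for Wiener Measure

### §1.1. The current.

We write $\|\cdot\|_p$, $p\ge1$, for the $L^p$ norm of a random variable. For a random distribution $F$ and $m=1,2$, put
$$\|F\|_{-m}=\sup\{\|\langle F,f\rangle\|_2:\ \operatorname{diam}\operatorname{supp}f\le2,\ \|f\|_{C^m}\le1\}.$$
Thus $\|F'\|_{-2}\le\|F\|_{-1}$.

Under $\nu$ we have $dS=dB-S\,dx$, where the martingale $B$ has covariance $(1-SS^{T})dx$. Hence
$$dA=S\times dB,\qquad dB=-S\times dA,\qquad dB\times dA=2S\,dx.\tag{1.1.1}$$
By Burkholder's inequality,
$$\|S(x)-S(y)\|_p\le C_p|x-y|^{1/2},\qquad\|\langle J,f\rangle\|_p\le C_p\|f\|_{L^2}.\tag{1.1.2}$$

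For $0<h\le1$, let $J_h=\sum_jS(jh)\times S(jh+h)\,\delta_{jh}$. With $x_h=h\lfloor x/h\rfloor$, we have
$$\langle J-J_h,f\rangle=\int\big(f(x)S(x)-f(x_h)S(x_h)\big)\times dS(x).$$
Therefore
$$\|J-J_h\|_{-1}\le Ch^{1/2}.\tag{1.1.3}$$
In the same way, the primitive $A_h$ of $J_h$ which vanishes at $0$ tends to $A$ in $L^2(\nu)$, locally uniformly in $x$.

Let $\rho$ be the reflection $(\rho S)(x)=S(-x)$. It preserves $\nu$, and the Riemann sums show that $A[\rho S]=\rho A[S]$. So $\rho$ preserves admissible solutions.

**(1.1.4) Lemma.** *Suppose $S$ and $\tilde S$ are defined on one probability space, and both have laws at most $\kappa\nu$. Put $\delta=\|S-\tilde S\|_{-2}$. Then*
$$\sup_x\|S(x)-\tilde S(x)\|_2\le C_\kappa\delta^{1/7},\qquad\|J[S]-J[\tilde S]\|_{-1}\le C_\kappa\delta^{1/21}.$$

Proof. Mollifying at scale $h\le1$ and using (1.1.2), we bound the first quantity by $C_\kappa(h^{1/2}+h^{-3}\delta)$. The sum $\langle J_h,f\rangle$ has at most $C/h$ terms, so (1.1.3) bounds the second by $C_\kappa(h^{1/2}+h^{-1}\delta^{1/7})$. Optimize $h$ in each case, noting that $\delta\le4$. //

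**(1.1.5) Lemma.** *An admissible solution has a version with the Hölder continuity stated in (0.1.4).*

Proof. Test the equation against a mollifier of width $h\le 1$. By (1.1.2),
$$\|S_t(x)-S_s(x)\|_p\le C(h^{1/2}+|t-s|h^{-3/2}).$$
Take $h=|t-s|^{1/2}$ and apply Kolmogorov's criterion. //

### §1.2. A mollified identity.

A smooth path satisfies $S'+S\times J=0$. We need a substitute for Brownian paths. Fix a smooth probability density $\eta$ supported in $[0,1]$, and put $\eta_h=h^{-1}\eta(\cdot/h)$. Define
$$F^h(x)=\langle F,\eta_h(\cdot-x)\rangle,\qquad\mathcal E^h=(S^h)'+S^h\times J^h.$$

**(1.2.1) Lemma.** *Under $\nu$, $\|\int_y^x\mathcal E^h\|_2\le Ch^{1/2}$, locally uniformly in $x,y$.*

Proof. By (1.1.1),
$$\mathcal E^h(x)=\int\eta_h(y-x)\,(S(x)-S(y))\times dA(y)+(S^h(x)-S(x))\times J^h(x)-S^h(x).$$
Hence $\|\mathcal E^h(x)\|_2\le C$.

Let $\mathbb E_x$ denote conditional expectation given the path up to $x$, and let $H(s)=\int_0^s\eta_h$. We have $\mathbb E_xS(x+s)=e^{-s}S(x)$. Itô's product rule and the last formula in (1.1.1) give
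$$\mathbb E_x\big[S(x+s)\times J^h(x)\big]=2H(s)e^{-s}S(x).$$
Therefore
$$\mathbb E_x\mathcal E^h(x)=S(x)\int_0^h\eta_h(s)(2H(s)-1)e^{-s}\,ds=O(h),$$
because $\int\eta_h(2H-1)=0$.

Now $\mathcal E^h(x)$ depends only on the path up to $x+h$. So $\mathbb E[\mathcal E^h(x_1)\cdot\mathcal E^h(x_2)]$ is $O(h)$ when $|x_1-x_2|\ge h$, and is bounded otherwise. Integrate in $x_1$ and $x_2$. //

## §2. Rank One Transformations

### §2.1. The Weyl line.

Let $\sigma$ be the vector of Pauli matrices. For $\xi\in\mathbb C^3$ put $\hat\xi=-\frac i2\xi\cdot\sigma$, so that cross products become commutators. For a nonzero $2\times1$ or $2\times2$ matrix $M$, define $p(M)\in\mathbb R^3$ by
$$MM^\dagger/\operatorname{tr}(MM^\dagger)=\tfrac12(1+p(M)\cdot\sigma).$$
When $M$ has rank one, $p(M)$ lies in $S^2$ and depends only on the image of $M$.

The derivative of $p$ at $M$ in the direction $\hat\xi M$ is $\xi\diamond p(M)$, where
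$$\xi\diamond q=\operatorname{Re}\xi\times q+\operatorname{Im}\xi-(\operatorname{Im}\xi\cdot q)\,q.$$
For $v\in S^2$, we let $i$ act on the tangent plane at $v$ as $v\times(\cdot)$. If $X^\perp$ is the tangential part of $X\in\mathbb R^3$, then
$$(zX)\diamond v=-izX^\perp,\qquad z\in\mathbb C.\tag{2.1.1}$$

Throughout the paper,
$$\lambda=a+ib,\quad b>0,\qquad\lambda^*=-\bar\lambda,\qquad c=2b/|\lambda|^2.$$
Suppose $\psi\ne0$ solves $\psi'=\lambda\hat S\psi$. Put $v=p(\psi)$ and $r=S\cdot v$. Then
$$v'=-i\lambda S^\perp=a\,S\times v+b(S-rv),\qquad(\log|\psi|^2)'=br.\tag{2.1.2}$$

We call $\psi$ a *Weyl solution* if it tends to $0$ at $-\infty$. Since Wronskians are constant, there is at most one, up to a scalar. When it exists we write $v=v_\lambda[S]$.

Let $M(x,y)\in SL(2,\mathbb C)$ be the transfer matrix from $y$ to $x$. In special unitary bases whose first vectors point along $\psi(y)$ and $\psi(x)$, it is upper triangular, with first diagonal entry $|\psi(x)|/|\psi(y)|$. It follows that
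$$|p(M(x,y))-v(x)|\le C\exp\Big(-b\int_y^xr\Big).\tag{2.1.3}$$
So if a Weyl solution exists, then
$$\|M(x,y)\|\to\infty\quad\text{and}\quad p(M(x,y))\to v_\lambda(x)\quad\text{as }y\to-\infty.\tag{2.1.4}$$
In particular $v_\lambda$ is a measurable function of $S$.

### §2.2. The transformations.

Let $R=R(v)$ be rotation about $v$ through the angle $2\arg\lambda$. It multiplies tangent vectors by $\lambda/\bar\lambda=1+ic\lambda$, so
$$RX=X-c\,(\lambda X)\diamond v.\tag{2.2.1}$$
Taking $v=v_\lambda[S]$, define
$$T_\lambda S=\tilde S=RS=S-cv'.\tag{2.2.2}$$
This map commutes with $SO(3)$.

Let $P=\frac12(1+v\cdot\sigma)$. The rotation $R$ is conjugation by
$$Q=\lambda^{-1}P+\bar\lambda^{-1}(1-P)=a|\lambda|^{-2}+c\hat v,\qquad Q^{-1}=a-2b\hat v.$$
By (2.2.2), $Q'=\hat S-Q\hat SQ^{-1}$. Hence $Q^{-1}Q'=[Q^{-1},\hat S]$, which says that
$$R'X=R(\Omega\times X),\qquad\Omega=2b\,S\times v.\tag{2.2.3}$$
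This holds along every solution $v$ of (2.1.2).

**(2.2.4) Proposition.** *If $S$ has Weyl solutions at $\lambda_1\ne\lambda_2$, then $T_{\lambda_2}T_{\lambda_1}S$ and $T_{\lambda_1}T_{\lambda_2}S$ are defined and equal.*

Proof. Put $D(z)=1-zQ$. Up to a scalar, this is the loop displayed in §0.2. Comparing powers of $z$, we find
$$D'+zD\hat S=z\hat{\tilde S}D.\tag{2.2.5}$$
The matrix $D(z)$ is bounded in $x$, and is invertible for $z\ne\lambda,\bar\lambda$. For such $z$ it therefore takes a Weyl solution for $S$ to one for $\tilde S$. At $z=\lambda$ it annihilates the Weyl solution.

Thus both compositions are defined. Each is given by a product
$$(1-zQ_2)(1-zQ_1)$$
which annihilates the Weyl solution for $S$ at $z=\lambda_1$ and at $z=\lambda_2$. The transformed path is $\hat S-(Q_1+Q_2)'$.

The two products differ by $z(q_0+zq_1)$, where $q_0,q_1$ lie in the quaternions $\mathbb R\oplus\mathfrak{su}(2)$. The polynomial $\det(q_0+zq_1)$ is real, has degree at most two, and vanishes at $\lambda_1,\lambda_2,\bar\lambda_1,\bar\lambda_2$. It is therefore zero. Since the determinant is the squared norm on quaternions, $q_0=0$. So $Q_1+Q_2$ is the same for both orders. //

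### §2.3. Invariance of Wiener measure.

**(2.3.1) Proposition.** *For each $\lambda$, $\nu$-a.e. path has a Weyl solution. The map $T_\lambda$ is an automorphism of $(\mathcal X,\nu)$, with inverse $\rho T_{\lambda^*}\rho$. The pair $(S,v_\lambda)$ is a stationary diffusion whose one point law is*
$$dm=\mathrm{const}\cdot e^{2b\,S\cdot v}\,dS\,dv.$$

Proof. On $S^2\times S^2$ consider
$$\mathcal L_\lambda=\tfrac12\Delta_S+Y,$$
where $Y$ is the vector field in $v$ given by (2.1.2). We have
$$\Delta_Sr=-2r,\quad|\nabla_Sr|^2=1-r^2,\quad\operatorname{div}Y=-2br,\quad Yr=b(1-r^2).$$
In the formal adjoint of $\mathcal L_\lambda$ relative to $m$, the term of order zero is
$$b\Delta_Sr+2b^2|\nabla_Sr|^2-\operatorname{div}Y-2bYr=0.$$
So the adjoint is
$$\mathcal L^{\rm rev}=\tfrac12\Delta_S+2b(v-rS)\cdot\nabla_S-Y.$$

Both operators generate stochastic differential equations with smooth coefficients on a compact manifold. Their semigroups therefore preserve smooth functions, and are adjoint in $L^2(m)$. It follows that $m$ is invariant. If $Z=(S,v)$ is the stationary $\mathcal L_\lambda$-diffusion, then $Z(-x)$ has generator $\mathcal L^{\rm rev}$. The component $S$ has law $\nu$.

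We next identify $v$. By Itô's formula,
$$dr=v\cdot dB+\big(b(1-r^2)-r\big)\,dx.\tag{2.3.2}$$
Average this over a long interval, and let $\mathcal I$ be the translation invariant $\sigma$-algebra. The ergodic theorem gives
$$\mathbb E[r\mid\mathcal I]=b\,\mathbb E[1-r^2\mid\mathcal I]>0\quad\text{a.s.}$$
Hence $\int_y^0r\to+\infty$ as $y\to-\infty$. By (2.1.2), $v=v_\lambda[S]$.

Now change variables by $\mathcal R(S,v)=(\tilde S,v)=(R(v)S,v)$. For fixed $v$ this is an isometry in $S$ which preserves $r$. So it preserves both $m$ and $\Delta_S$. By (2.2.3), the first order part of $\mathcal L^{\rm rev}$ moves $\tilde S$ with velocity
$$R\big(2b(v-rS)-\Omega\times S\big)=0.$$
It moves $v$ with velocity $i\lambda S^\perp=-i\lambda^*\tilde S^\perp$. Thus $\mathcal R$ carries $\mathcal L^{\rm rev}$ to $\mathcal L_{\lambda^*}$.

Consequently $(\rho\tilde S,\rho v)$ is the stationary $\mathcal L_{\lambda^*}$-diffusion. So $\tilde S$ has law $\nu$, and $\rho v=v_{\lambda^*}[\rho\tilde S]$. Since $2\arg\lambda+2\arg\lambda^*=2\pi$, we obtain $T_{\lambda^*}\rho T_\lambda=\rho$. Interchanging $\lambda$ and $\lambda^*$ completes the proof. //

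### §2.4. The transformed current.

Products of $J=A'$ with $C^1$ functions are defined pathwise, by integration by parts. Put
$$V=\lambda J-\lambda^2S.$$

**(2.4.1) Lemma.** *For $\nu$-a.e. $S$, we have $J[T_\lambda S]=J-c\,V\diamond v_\lambda$.*

Proof. Write
$$\tilde S(x)\times\tilde S(x+h)=R(x)\big(S(x)\times S(x+h)\big)+\tilde S(x)\times\big(R(x+h)-R(x)\big)S(x+h).$$
Multiply by $f(x)$ and sum over $x\in h\mathbb Z$. By (1.1.3) and invariance, the left side tends to $\langle J[\tilde S],f\rangle$. On the right, $R$ is $C^1$ with a deterministic bound on $R'$, and $A_h\to A$. Using (2.2.3), we get
$$J[\tilde S]=RJ+\tilde S\times R'S=RJ+R\Omega.$$
Now apply (2.2.1) to $RJ$, and note that
$$R\Omega=-2ib(\lambda/\bar\lambda)S^\perp=c\,(\lambda^2S)\diamond v.\qquad//$$

# Part II. The Flow

## §3. Existence

### §3.1. Large spectral parameter.

Fix $\lambda_0$ with positive real and imaginary parts and $|\lambda_0|\ge2$. Constants may depend on $\lambda_0$.

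**(3.1.1) Lemma.** *For $\lambda=N\lambda_0$ with $N\ge1$,*
$$\big\|v_\lambda-v_{\lambda^*}+2a|\lambda|^{-2}J\big\|_{-1}\le CN^{-3/2}.$$

Proof. We treat $\lambda$ and $\lambda^*$ together by allowing $a$ to have either sign. Write $F\approx G$ if $\|F-G\|_{-1}\le CN^{-1/2}$.

Under $m$, the variable $1-r$ has density proportional to $e^{-2bs}$ on $[0,2]$. Also $|v-S|^2=2(1-r)$ and $|v'|\le|\lambda||v-S|$. Hence
$$\|1-r\|_p\le C_pN^{-1},\quad\|v-S\|_p\le C_pN^{-1/2},\quad\|v'\|_p\le C_pN^{1/2}.\tag{3.1.2}$$
In particular $v\approx S$ and $v'\approx S'$.

Integrate (2.3.2) against $fv$. The left side becomes $\int(fv)'(1-r)\,dx$, and $v\cdot dB$ has quadratic variation $(1-r^2)dx$. Both of these terms are $O(N^{-1/2})$ in $L^2$. Thus $b(1-r^2)v\approx rv$, and so
$$2b(1-r)v\approx S.\tag{3.1.3}$$

Next, $S\times v'\,dx=d(S\times v)+v\times dS$. Together with (3.1.2), this gives $S\times v'\approx J$. By (2.1.2), (3.1.2) and (3.1.3),
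$$(v-S)\times v'=a(1-r)(S+v)-b(1-r)\,S\times v\approx(a/b)S.$$
Therefore $v\times v'\approx J+(a/b)S$.

Finally, solving (2.1.2) for $S^\perp=S-rv$ gives the exact formula
$$v-S=(1-r)v-|\lambda|^{-2}(b\,v'+a\,v\times v').$$
It follows that
$$N(v-S)\approx N\Big(\frac1{2b}-\frac{a^2}{b|\lambda|^2}\Big)S-\frac{Nb}{|\lambda|^2}S'-\frac{Na}{|\lambda|^2}J.$$
Only the last term changes with the sign of $a$. //

### §3.2. One time step.

For $\lambda=2^n\lambda_0$, $n\ge0$, put
$$\Theta_n=T_\lambda T_{\lambda^*}^{-1},\qquad\epsilon_n=\frac{4ab}{|\lambda|^4}=4^{-n}\epsilon_0\le1,\qquad\gamma=\frac1{42}.$$

**(3.2.1) Proposition.** *If $k\ge1$ and $k\epsilon_n\le1$, then under $\nu$*
$$\|\Theta_n^kS-S-k\epsilon_nJ'\|_{-2}\le C(k\epsilon_n)^{1+\gamma}.$$

Proof. Put $N=2^n$ and drop the subscript $n$. By (2.2.2) and (3.1.1),
$$\|T_\lambda S-T_{\lambda^*}S-\epsilon J'\|_{-2}\le CN^{-5/2}.$$
Since $|v|=1$, (2.2.2) also gives $\|T_{\lambda^*}S-S\|_{-2}\le C/N$. By (1.1.4), we may then replace $J$ by $J\circ T_{\lambda^*}$ at a cost of $C\epsilon N^{-1/21}$. Composing with the measure-preserving map $T_{\lambda^*}^{-1}$ proves the case $k=1$.

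Compose that case with $\Theta^j$ and sum over $0\le j<k$:
$$\Big\|\Theta^kS-S-\epsilon\sum_{j<k}J'\circ\Theta^j\Big\|_{-2}\le Ck\epsilon^{1+\gamma}.$$
In particular $\|\Theta^jS-S\|_{-2}\le Cj\epsilon$ for all $j\ge0$. By (1.1.4),
$$\|J\circ\Theta^j-J\|_{-1}\le C(j\epsilon)^{2\gamma}.$$
Inserting this in the sum proves the proposition. //

### §3.3. Proof of (a) of (0.1.4).

Let $\mathcal G$ be the group generated by the $\Theta_n$. By (2.2.4) and (2.3.1), it is a commutative group of automorphisms of $(\mathcal X,\nu)$. Give it the metric
$$d(F,G)=\|FS-GS\|_{-2}.$$
Invariance of $\nu$ makes $d$ right invariant, and commutativity then makes it biinvariant. In particular
$$d(F^k,G^k)\le|k|\,d(F,G),\qquad k\in\mathbb Z.\tag{3.3.1}$$

We first check that the completion of $\mathcal G$ consists of automorphisms. Let $F_n$ be a Cauchy sequence. By (1.1.4), $(F_nS)(x)$ is Cauchy in $L^2$ for each $x$. The modulus of continuity of $F_nS$ has a law independent of $n$. So $F_n$ converges in probability in $\mathcal X$, and in the metric $d$, to a measure-preserving map. The associated isometries of $L^2(\nu)$ converge strongly, so such limits respect composition. Since $F_n^{-1}$ is also Cauchy, the limit is invertible.

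Now apply (3.2.1) to $\Theta_{n+1}^4$ and to $\Theta_n$. The main terms agree, so
$$d(\Theta_{n+1}^4,\Theta_n)\le C\epsilon_n^{1+\gamma}.$$
Put $\Phi_t^n=\Theta_n^{\lfloor t/\epsilon_n\rfloor}$. By (3.3.1) and the bound $d(\Theta_n,1)\le C\epsilon_n$,
$$d(\Phi_t^{n+1},\Phi_t^n)\le C(1+|t|)\epsilon_n^\gamma.$$
This is summable, so $\Phi_t=\lim\Phi_t^n$ exists. The limits form a one parameter group which commutes with $SO(3)$, and $d(\Phi_t,\Phi_s)\le C|t-s|$.

Pass to the limit in (3.2.1) and compose with $\Phi_s$:
$$\|\Phi_{s+t}S-\Phi_sS-t\,J'\circ\Phi_s\|_{-2}\le Ct^{1+\gamma},\qquad0\le t\le1.$$
By (1.1.4), $J\circ\Phi_s$ is continuous in $s$ for the norm $\|\cdot\|_{-1}$. Summing over fine partitions gives (ii) of (0.1.3), with the integral taken in $L^2(\nu)$. The process is continuous in probability, so it has a jointly measurable version. This version is admissible with $\kappa=1$, and (1.1.5) gives the Hölder continuity. //

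## §4. Uniqueness

### §4.1. The transformations preserve solutions.

**(4.1.1) Proposition.** *If $S_t$ is an admissible solution, then so are $T_\lambda S_t$ and $T_\lambda^{-1}S_t$, with the same constant $\kappa$.*

Proof. Since $T_\lambda^{-1}=\rho T_{\lambda^*}\rho$, it suffices to treat $T_\lambda$. Condition (i) follows from (2.3.1). Put $v_t=v_\lambda[S_t]$. We will prove that
$$\langle v_t-v_s,f\rangle=\int_s^t\langle V_\tau\diamond v_\tau,f\rangle\,d\tau.\tag{4.1.2}$$
Condition (ii) then follows from (2.2.2) and (2.4.1), because
$$\partial_t(S-cv')=(J-c\,V\diamond v)'=J[T_\lambda S]'.$$

*Step (1): mollification.* Take the continuous version of $S$. Almost surely, $\sup_{|x|\le l}|A_\tau(x)|$ is locally integrable in $\tau$ for every $l$, and (ii) holds for all $s,t,f$ at once. So $S^h$ is smooth in $x$, absolutely continuous in $t$, and satisfies $\partial_tS^h=(J^h)'$. With $U^h=\lambda S^h$, we therefore have
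$$\partial_tU^h-(V^h)'+U^h\times V^h=\lambda^2\mathcal E^h.$$

Let $M^{(h)}$ be the transfer matrix for $\hat U^h$. Duhamel's formula gives
$$\begin{aligned}\partial_tM^{(h)}(x,y)={}&\hat V^h(x)M^{(h)}(x,y)-M^{(h)}(x,y)\hat V^h(y)\\&+\lambda^2\int_y^xM^{(h)}(x,w)\,\hat{\mathcal E}^h(w)\,M^{(h)}(w,y)\,dw.\end{aligned}\tag{4.1.3}$$
Since $|S^h|\le1$, the matrix $M^{(h)}$ and its first spatial derivatives have deterministic bounds on compact sets. They converge locally uniformly to $M$ and its derivatives.

Integrate the last term of (4.1.3) by parts in $w$. By (1.2.1) and condition (i), it tends to zero in $L^1$, uniformly in time and locally uniformly in $x,y$.

*Step (2): the limit $h\to0$.* Let $G(M)\xi$ be the derivative of $p$ at $M$ in the direction $M\hat\xi$. Apply $p$ to $M^{(h)}$, and test against $f(x)g(y)$. The terms containing $J^h=(A^h)'$ converge after one integration by parts. We obtain
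$$\begin{aligned}&\iint fg\,\big(p(M_t)-p(M_s)\big)\,dx\,dy\\&\qquad=\int_s^t\!\iint fg\,\big(V_\tau(x)\diamond p(M_\tau)-G(M_\tau)V_\tau(y)\big)\,dx\,dy\,d\tau.\end{aligned}\tag{4.1.4}$$

*Step (3): the limit $y\to-\infty$.* Take $\int g=1$, and translate $g$ to $-\infty$. By (2.1.4), $p(M)\to v$, and hence $\partial_xp(M)=(\lambda S)\diamond p(M)\to v'$. Both limits hold boundedly, for $\nu$-a.e. path. So the left side of (4.1.4) and the first term on the right converge to the two sides of (4.1.2).

The function $G$ is smooth and homogeneous of degree zero on nonzero matrices. It vanishes on matrices of rank one, together with its derivatives along right translations, because right translation does not change the image. Since $\det M=1$ and $\|M\|\to\infty$, every limit point of $M/\|M\|$ has rank one. Hence $G(M(x,y))$ and $\partial_yG(M(x,y))$ tend to zero boundedly.

Now integrate the remaining term by parts in $y$. The oscillation of $A$ on the support of $g$ is bounded in $L^2(\nu)$, independently of the translation. By the Cauchy–Schwarz inequality, the term tends to zero in $L^1(\nu)$. By (i), so does its time integral. This proves (4.1.2). //

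### §4.2. Proof of (b) of (0.1.4).

An admissible solution satisfies $\|S_t-S_s\|_{-2}\le C_\kappa|t-s|$. Inserting (1.1.4) in the equation, we get
$$\|S_{s+\epsilon}-S_s-\epsilon J[S_s]'\|_{-2}\le C_\kappa\epsilon^{1+2\gamma}.$$
Together with (3.2.1), this gives
$$\|S_{s+\epsilon_n}-\Theta_nS_s\|_{-2}\le C_\kappa\epsilon_n^{1+\gamma}.$$

By (4.1.1), the same bound applies to the solution $\Theta_n^{-j-1}S_t$, for every integer $j$. Taking $s=j\epsilon_n$, we find
$$\|\Theta_n^{-j-1}S_{(j+1)\epsilon_n}-\Theta_n^{-j}S_{j\epsilon_n}\|_{-2}\le C_\kappa\epsilon_n^{1+\gamma}.$$
If $t\in I$ is an integer multiple of some $\epsilon_l$, then summing over $j$ yields
$$\|\Phi_{-t}^nS_t-S_0\|_{-2}\le C_\kappa|t|\epsilon_n^\gamma,\qquad n\ge l.$$
Let $n\to\infty$, using (i). We conclude that $\Phi_{-t}S_t=S_0$, so $S_t=\Phi_tS_0$. Such $t$ are dense in $I$, and both sides are continuous in $t$ for $\|\cdot\|_{-2}$. //

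# Part III. Lattices and Loops

## §5. Limits of Spin Chains

### §5.1. Proof of (0.1.6).

We first note that the solutions in the statement exist. For the integrable chain, global existence for $\nu^{(h)}$-a.e. initial value and invariance of $\nu^{(h)}$ are proved in [KMV1]. For the classical chain, the vector field is Lipschitz for the norm $\sup_j2^{-|j|}|X_j|$. Its flow is the limit of the flows of finite chains with free ends, and these preserve the marginals of $\nu^{(h)}$ by Liouville's theorem.

Under $\nu^{(h)}$ the steps are isotropic, and $(1-X_j\cdot X_{j+1})/h$ converges with all moments to a standard exponential variable. Thus a step has conditional mean $-hX_j+o(h)$, conditional covariance $h(1-X_jX_j^T)+o(h)$, and $L^p$ norm $O(h^{1/2})$. By the usual diffusion approximation (see [EK]), the interpolated path converges in law to $\nu$. Burkholder's inequality gives
$$\|X_j-X_l\|_p\le C_p|jh-lh|^{1/2}.$$

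Summing (0.1.5) by parts,
$$\frac d{dt}\,h\sum_jf(jh)X_j=-\sum_j\frac{f(jh+h)-f(jh)}h\,K_j.\tag{5.1.1}$$
For fixed $p$ and small $h$, the $K_j$ are martingale differences with
$$\|K_j\|_p\le C_ph^{1/2},\qquad\|K_j-X_j\times X_{j+1}\|_p\le C_ph^{3/2}.$$

We claim that $\|X_j(t)-X_j(s)\|_p\le C_p|t-s|^{1/4}$. For $|t-s|\le h^2$ this follows from $\|\dot X_j\|_p\le C_ph^{-3/2}$. For $h^2\le|t-s|\le1$, use (5.1.1) with a normalized tent function of width $|t-s|^{1/2}$, as in (1.1.5). Hence the interpolated fields are tight in $C(\mathbb R^2,S^2)$. Any limit $S_t$ has law $\nu$ at every time.

Fix $f\in C_c^\infty$ and $0<\delta\le1$. Let $X$ denote the interpolated path, and put $y_j=\delta\lfloor jh/\delta\rfloor$. Up to an error which tends to zero in $L^2$ as $h\to0$, the sum on the right of (5.1.1) differs from $\langle J_\delta[X],f'\rangle$ by
$$\sum_j\big(f'(jh)X_j-f'(y_j)X(y_j)\big)\times(X_{j+1}-X_j).$$
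Splitting each step into its conditional mean and a martingale difference, we bound this by $C\delta^{1/2}$ in $L^2$.

The functional $\langle J_\delta,f'\rangle$ is bounded and continuous on $\mathcal X$. So the limit satisfies
$$\Big\|\langle S_t-S_s,f\rangle+\int_s^t\langle J_\delta[S_\tau],f'\rangle\,d\tau\Big\|_2\le C|t-s|\delta^{1/2}.$$
Let $\delta\to0$ and use (1.1.3). The limit is an admissible solution, and (b) of (0.1.4) identifies it. //

### §5.2. White noise.

Consider the integrable chain, and transport a frame in parallel along the interpolated path. Let $\vartheta_j$ be the length of the $j$th step, and $e^{i\alpha_j}$ its direction in this frame. Put
$$u_j=\frac2h\tan(\vartheta_j/2)\,e^{i\alpha_j}.$$
Under $\nu^{(h)}$, with a uniformly chosen initial frame, the $u_j$ are independent, with density proportional to $(1+h^2|u|^2/4)^{-2-2/h}$. Ishimori [I] (see also [KMV1]) showed that, up to a phase depending only on $t$, they solve the focusing Ablowitz–Ladik system
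$$i\dot u_j+h^{-2}(u_{j+1}-2u_j+u_{j-1})+\tfrac14|u_j|^2(u_{j+1}+u_{j-1})=0.\tag{5.2.1}$$

Let $w_t^h$ be the piecewise linear path with $w_t^h(0)=0$ and slope $u_j(t)$ on $[jh,jh+h]$. Brackets denote classes in $C(\mathbb R,\mathbb C)/U(1)$. We identify white noise with its primitive $w$.

**(5.2.2) Proposition.** *For any $t_1,\dots,t_n$, the joint law of the $[w_{t_i}^h]$ converges to that of the $\Psi_{t_i}[w]$.*

Proof. At a fixed time, the frame and $w^h$ together form a random walk on $SO(3)\times\mathbb C$. By the diffusion approximation, it converges in law to the parallel frame of a Brownian path together with the antidevelopment.

The pairs $(X_{t_i},[w_{t_i}^h])$ are therefore jointly tight. In any limit, the second component of each pair is the class of the antidevelopment of the first. By (0.1.6), the first components have the joint law of the $\Phi_{t_i}S$. //

## §6. The Circle

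### §6.1. Reduction.

Let $\mu$ be $\nu_L^{\rm loop}$ or $\nu_L^{\rm per}$. It is invariant under translations, rotations and $\rho$. On intervals of length $L/2$ it has bounded density relative to $\nu$. Thus $J$ is defined $\mu$-a.e., and the estimates of §1 carry over by subdivision.

Almost surely $S(x+L)=gS(x)$, where $g=1$ for loops, and $g=k(L)k(0)^{-1}$ for periodic noise. We also write $g$ for a lift to $SU(2)$.

Apart from §1 and pathwise identities, §§2.4, 3.2, 3.3 and 4 use only two facts about the measure. These are the first two assertions of (2.3.1), and the estimate (3.1.1). They are needed only at the parameters $2^n\lambda_0$ and $2^n\lambda_0^*$. So (0.1.9) follows from (6.2.1) and (6.3.1) below.

### §6.2. The periodic Weyl line.

Let $\Delta_S(z)$ now denote the trace of $g^{-1}M(L,0)$ at the spectral parameter $z$. Call $\lambda$ *good* if $\Delta_S(\lambda)\notin[-2,2]$ for $\mu$-a.e. $S$. In that case the eigenvalue $\alpha$ with $|\alpha|>1$ gives a Weyl solution, and $v_\lambda(x+L)=gv_\lambda(x)$. Moreover $v_\lambda(0)$ is the attracting fixed point of the Möbius map $v(0)\mapsto g^{-1}v(L)$, with multiplier $\Lambda=\alpha^{-2}$.

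**(6.2.1) Lemma.** *One can choose $\lambda_0$ so that all $2^n\lambda_0$ and $2^n\lambda_0^*$ are good. For such a choice, (3.1.1) holds under $\mu$ with $N=2^n$.*

Proof. Let $\lambda$ be $N$ times a fixed point of the upper half plane, and put $h=N^{-1/2}$. Suppose that $\sup|S^h-S|\le\delta$. Along any solution of (2.1.2),
$$(S^h\cdot v)'\ge b(1-r^2)-|\lambda|\delta-CN^{1/2}.$$
For a small fixed $\delta$ and large $N$, this is positive wherever $S^h\cdot v=1/2$. So the cap $\{S^h\cdot v\ge1/2\}$ is forward invariant. By Brouwer's theorem there is a solution with $v(L)=gv(0)$ and $r\ge1/4$ everywhere. It equals $v_\lambda$, and $\Delta_S(\lambda)\notin[-2,2]$.

For each path this applies once $N$ is large, while $\Delta_S(0)\in[-2,2]$. Hence $\Delta_S$ is a nonconstant entire function, and $\Delta_S^{-1}[-2,2]$ has area zero. By Fubini's theorem almost every $\lambda$ is good. This proves the first statement.

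The condition $\sup|S^h-S|\le\delta$ fails with $\mu$-probability $O(N^{-4})$, by the Hölder estimates for Brownian paths. So
$$\int_{x-L/4}^xr\ge L/16$$
outside an event of probability $O(N^{-4})$. The same is true under $\nu$, by (3.1.2). Using (2.1.3), we obtain for both measures
$$\|v_\lambda(x)-p(M(x,x-L/4))\|_2\le CN^{-2}.$$

Make this replacement for $v_\lambda$ and $v_{\lambda^*}$ in (3.1.1). For a test function supported in an interval of length $L/4$, the resulting expression involves only an interval of length $L/2$. The estimate therefore passes from $\nu$ to $\mu$. A partition of unity completes the proof. //

### §6.3. Invariance.

**(6.3.1) Lemma.** *If $\lambda$ and $\lambda^*$ are good, then $T_\lambda$ preserves $\mu$, and its inverse is $\rho T_{\lambda^*}\rho$.*

Proof. Let $P_\lambda$ be the law on $[0,L]$ of the stationary diffusion $Z=(S,v)$ of §2.3. We showed there that the map
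$$\iota:Z\mapsto\mathcal RZ(L-\cdot)$$
carries $P_\lambda$ to $P_{\lambda^*}$. We will condition both measures on closing up.

Under $P_\lambda$, given $S$ on $[0,L]$, the point $v(0)$ has density proportional to $e^{2br(0)}$. The derivative of the map $v(0)\mapsto v(L)$ has modulus $\exp(-b\int_0^Lr)$. Below, $F$ is a bounded continuous function of the path which vanishes unless $\int_0^Lr$ exceeds some positive constant.

*Periodic noise.* Include the parallel frame $k$ in $Z$. Since $\Omega\cdot S=0$, (2.2.3) shows that $Rk$ is parallel along $\tilde S$. So $\iota$, extended by $k\mapsto Rk$, still carries $P_\lambda$ to $P_{\lambda^*}$. Since $Rv=v$, it preserves the event
$$E_\delta=\{|k(L)^{-1}v(L)-k(0)^{-1}v(0)|<\delta\}.$$

The Möbius maps $v(0)\mapsto g^{-1}v(L)$ range over a compact set, and are uniformly contracting at points where $F\ne0$. So on $E_\delta\cap\{F\ne0\}$, for small $\delta$, the point $v(0)$ lies within $C\delta$ of the attracting fixed point. Integrating over $v(0)$ and using dominated convergence, we find
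$$\frac1{\pi\delta^2}\int_{E_\delta}F\,dP_\lambda\longrightarrow C_{b,L}\int F\,\frac{e^{2br(0)}}{|1-\Lambda|^2}\,d\mu.\tag{6.3.2}$$
On the right, $v=v_\lambda[S]$ and the initial frame is uniform over $S(0)$.

*Loops.* Choose any Riemannian metric on $S^2\times S^2$ with volume element $dS\,dv$. Let $E_\delta$ be the event that $Z(0)$ and $Z(L)$ are within distance $\delta$, and normalize by the volume of a Euclidean four dimensional ball of radius $\delta$.

Condition on $S(0)$ and on $S(L)=\exp_{S(0)}(\delta\xi)$. Brownian bridges depend weakly continuously on their endpoints. The integral over $v(0)$ is as before, with $\pi$ replaced by the area of the slice of the unit tangent ball over $\xi$. Integrating in $\xi$ gives the right side of (6.3.2), with a constant independent of the metric. Since $\mathcal R$ preserves $dS\,dv$, the map $\iota$ takes the event for one such metric to the event for another.

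In both cases, therefore, $\iota$ carries the weighted measure in (6.3.2) to the corresponding measure for $\lambda^*$. It remains to compare the weights. We have $r(L)=r(0)$. By (2.2.5), $\Delta_{\tilde S}=\Delta_S$. Reflection of the path replaces $z$ by $-z$, and $\Delta_S(\bar z)=\overline{\Delta_S(z)}$. Hence the multiplier of the new path at $\lambda^*$ is $\bar\Lambda$, and the weights agree.

Dividing by them, we see that $\tilde S(L-\cdot)$ has law $\mu$. Hence so does $\tilde S$. Finally, $\rho v$ solves (2.1.2) for $\rho\tilde S$ at $\lambda^*$, and $r$ has positive mean over a period. Thus $\rho v=v_{\lambda^*}[\rho\tilde S]$, and the formula for the inverse follows as in (2.3.1). //

This completes the proof of (0.1.9).
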